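\documentclass[10pt,a4paper]{amsbook}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[utf8]{inputenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\Hh}{\mathcal H}
\renewcommand{\O}{\mathcal O}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[chapter]
\newtheorem{lemma}{Lemma}[chapter]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[chapter]
\newtheorem{remark}{Remark}[chapter]

\title{Zeta functions determine typical Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\chapter*{Introduction}

\subsection*{Resonances and the inverse problem}

Ruelle \cite{Ru} and Pollicott \cite{Po} attached to an Anosov flow a discrete set of complex numbers, the resonances, which govern the decay of its correlations. They can be computed from the periodic orbits. Let $X$ generate a $\mathcal C^\infty$ Anosov flow on a closed manifold $M$ of dimension $n$. For a periodic orbit $c$, possibly iterated, write $T_c$ for its period, $T_c^\#$ for its primitive period and $\mathcal P_c$ for its linearized Poincar\'e map. The eigenvalues of $\mathcal P_c$ are the \emph{multipliers} of $c$. The dynamical determinant and the Ruelle zeta function are given for $\operatorname{Re} z\gg1$ by
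\[
\zeta_X(z)=\exp\Big(-\sum_c\frac{T_c^\#}{T_c}\frac{e^{-zT_c}}{|\det(I-\mathcal P_c)|}\Big),\qquad
Z_X(z)=\exp\Big(-\sum_c\frac{T_c^\#}{T_c}e^{-zT_c}\Big).
\]
The first is entire and its zeros are the resonances. The second is meromorphic \cite{GLP,DZ}. Both have finite order when the flow is real-analytic, by Rugh \cite{Rug} and Fried \cite{Fr}, and more generally when it is Gevrey, by Guedes Bonthonneau and J\'ez\'equel \cite{BJ} (see \cite{Je} for a better bound).

For a Gevrey flow, the zeros and poles of these two functions therefore determine the list of periods. We ask whether they determine the flow. The list is \emph{unmarked}: it does not say which orbit has which period, nor on which manifold the flow lives.

Neither function is enough on its own. We have $Z_{-X}=Z_X$. If $X$ is the suspension of a diffeomorphism $F$, then the suspension of $F\times B$ with the same roof has the same determinant for every cat map $B$, since $B^m$ has $|\det(I-B^m)|$ fixed points. The two functions together do not always suffice either. They agree on Sunada's pairs of covers \cite{Su}. From de la Llave's examples \cite{Ll} one even gets conjugate flows with the same multipliers that are not $\mathcal C^1$ conjugate.

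We show that such coincidences are exceptional, in every dimension. Fix $s>1$ and write $\G^s$ for $s$-Gevrey. We call a transitive Anosov vector field \emph{non-degenerate} if it has a periodic orbit $\gamma$ whose multipliers are multiplicatively independent, and whose homoclinic orbits are in general position with respect to its eigendirections (Definition \ref{def:nd}). This holds for a residual set of vector fields (Proposition \ref{prop:generic}). In \S\ref{sec:measure} we fix a Gaussian measure $\PP$ on $\mathcal C^\infty(M)$, of full support and carried by $\G^s$ functions.

\begin{theorem}\label{thm:main}
Let $X_0$ be a non-degenerate transitive Anosov vector field of class $\G^s$ on $M$. For $\PP$-almost every positive function $\rho$, the vector field $X=X_0/\rho$ has the following property. Let $Y$ be a transitive Anosov vector field, of any Gevrey class, on a closed manifold $M'$ of any dimension. Assume that, with multiplicities, $Y$ and $X$ have the same resonances and $Z_Y$ and $Z_X$ have the same zeros and poles. Then there is a $\mathcal C^\infty$ diffeomorphism $\Psi:M'\to M$ such that $\Psi_*Y=X$.
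\end{theorem}

In particular, the flows determined by these data are $\mathcal C^\infty$ dense among transitive Anosov flows. We deduce Theorem \ref{thm:main} from a statement on periodic orbits, in which $Y$ need only be smooth.

\begin{theorem}\label{thm:periods}
Let $X_0$ be as above, non-degenerate along $\gamma$. For $\PP$-almost every positive $\rho$, the primitive periods of $X=X_0/\rho$ are linearly independent over $\Q$ and the following holds. Let $Y$ be a $\mathcal C^\infty$ transitive Anosov vector field on a closed manifold $M'$. Assume that $Y$ and $X$ have the same primitive periods, with multiplicities, and that the orbit $\gamma'$ of $Y$ with the period of $\gamma$ has the multipliers of $\gamma$. Then there is a $\mathcal C^\infty$ diffeomorphism $\Psi:M'\to M$ such that $\Psi_*Y=X$.
\end{theorem}

We make no pinching or bunching assumption, and $Y$ is not assumed to be close to $X$, or orbit equivalent to it. On the other hand, non-degeneracy rules out volume-preserving flows, and our use of cutoff functions rules out $s=1$. We do not treat these cases.

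\subsection*{Rigidity of periodic data}

Most known rigidity results start from a marking, that is, from a conjugacy. In dimension three, a conjugacy that preserves all multipliers is smooth \cite{LM,Ll}. In higher dimension this fails in general \cite{Ll}, and positive results need more structure, such as a contact form and bunching in the work of Gogolev and Rodriguez Hertz \cite{GR}.

Without a marking, the model result is Wolpert's theorem that a generic hyperbolic surface is determined by its length spectrum \cite{Wo}. It concerns a finite-dimensional family. For infinite-dimensional families of hyperbolic systems, the results that we know are local. Drach and Kaloshin \cite{DK1} proved local rigidity for expanding circle maps with a sparse spectrum. DeWitt, Durham, Marshall Reber and O'Hare \cite{DDMO} proved it for negatively curved metrics with exponentially separated lengths, a condition studied in \cite{Sc,DK2}. Humbert \cite{Hu} proved it near every hyperbolic surface.

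From \cite{DK1,DDMO} we borrow the principle that, for two nearby systems, matching the short orbits forces longer ones to match. Reading linearizing coordinates from the periods of orbits that shadow a homoclinic orbit is an idea used for marked spectra of billiards in \cite{BDKL}. We also adapt arguments of Journ\'e \cite{Jo}, Ma\~n\'e \cite{Ma} and Yomdin \cite{Yo}.

\subsection*{Differentiating the marking}

Here is the idea of the proof. The hypothesis gives a bijection $\sigma$ from the periodic orbits of $Y$ to those of $X$, about which nothing is known except that it preserves periods. The period of an orbit of $X$ is the integral of $\rho$ along it. Suppose that we could move $\rho$ in a direction $f$ while keeping the same $\sigma$. Every relation between the periods of $Y$ would then hold for the integrals of $f$ too. Localized functions $f$ would tell us where the orbits $\sigma(c)$ go.

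We make this precise twice. The first time, we consider orbits of $Y$ that follow a homoclinic orbit and then turn $k$ times around $\gamma'$. Their periods satisfy linear recurrences up to arbitrarily small exponential errors, and a counting argument shows that these recurrences can almost surely be differentiated in $\rho$. It follows that $\sigma$ comes from smooth maps defined on the stable and unstable manifolds of $\gamma'$.

These manifolds are dense, but without pinching the maps have no obvious modulus of continuity. To get one, we show that the marking of all homoclinic orbits is locally constant, which allows us to differentiate a second time. We then use the fact that a path in an unstable leaf contains points whose future avoids any given small ball.

\subsection*{Structure of the paper}

Chapter \ref{ch:random} contains the probabilistic estimates. In Chapter \ref{ch:local} we identify the homoclinic orbits of $Y$ with homoclinic orbits of $X$. In Chapter \ref{ch:global} we construct $\Psi$ and prove Theorems \ref{thm:main} and \ref{thm:periods}. We use the basic theory of Anosov flows (shadowing, expansivity, structural stability, Liv\v sic's theorem) as presented in \cite{FH}. The constant $C$ may change from line to line.

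\chapter{Periods of a random time change}\label{ch:random}

In this chapter, $X_0$ is any $\G^s$ Anosov vector field. For a periodic orbit $c$ and a function $f$, let $\ell_f(c)$ be the integral of $f$ along $c$, parametrized by $X_0$, and let $|c|=\ell_1(c)$. The period of $c$ for $X_0/\rho$ is $\ell_\rho(c)$. We fix $s'\in\left]1,s\right[$ and call functions of class $\G^{s'}$ \emph{test functions}.

Fix non-zero complex numbers $\nu_1,\dots,\nu_{n-1}$ of modulus less than $1$. Let $\E_A$ be the finite-dimensional space spanned by the sequences $(\omega^k)_k$, where $\omega=\nu^\alpha$ with $\alpha\in\N^{n-1}$ and $|\omega|>e^{-A}$. It contains the constants. Let $\E$ be the space of sequences that, for every $A$, agree with an element of $\E_A$ up to $\O(e^{-Ak})$. The result of this chapter is the following.

\begin{prop}\label{prop:diff}
Fix a periodic orbit $\gamma$, an integer $q\geq 1$ and a test function $f$. For almost every positive $\rho$, every sequence $(c_k)$ of periodic orbits satisfies
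\[
\big(\ell_\rho(c_k)-qk\,\ell_\rho(\gamma)\big)_k\in\E\quad\Longrightarrow\quad\big(\ell_f(c_k)-qk\,\ell_f(\gamma)\big)_k\in\E .
\]
\end{prop}

\section{The measure}\label{sec:measure}

Give $M$ a real-analytic structure compatible with its $\G^s$ structure (see \cite[Chapter 1]{BJ}). Choose finitely many analytic charts $\kappa_i:U_i\to\left]-\pi,\pi\right[^n$ and test functions $\chi_i$ compactly supported in $U_i$, such that the interiors of the sets $\{\chi_i=1\}$ cover $M$. Let $(e_p)$ enumerate the functions
\[
e^{-|m|^{1/s}}\chi_i\cos(m\cdot\kappa_i),\qquad e^{-|m|^{1/s}}\chi_i\sin(m\cdot\kappa_i),\qquad m\in\Z^n .
\]
We let $\PP$ be the law of $\rho=1+\sum_p\xi_pe_p$, where the $\xi_p$ are independent standard Gaussians. It has full support in $\mathcal C^\infty(M)$, and $\rho$ is almost surely $\G^s$.

By a partition of unity and Fourier series, a test function $f\neq0$ can be written $\sum\theta_pe_p$ with $\theta\in\ell^2$. Hence $\rho$ is the sum of a non-degenerate Gaussian multiple of $f$ and an independent random function. Fubini's theorem gives:
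\begin{itemize}
\item[(F)] a measurable set is $\PP$-null if it meets each line parallel to $f$ in a set of Lebesgue measure zero.
\end{itemize}
We recall that Suslin sets, that is, projections of Borel subsets of Polish spaces, are measurable.

Taking $f$ supported near a point of one periodic orbit and away from finitely many others, we see from (F) that the primitive periods of $X_0/\rho$ are almost surely independent over $\Q$. In particular, distinct periodic orbits have distinct periods.

\section{Clusters of periods}

We do not need to separate all periods from each other. It is enough that clusters be small.

\begin{lemma}\label{lem:cluster}
There is $B>0$ such that, almost surely, the following holds for every $\delta>0$ and every large enough integer $N$. Any interval of length $e^{-BN}$ contains $\ell_\rho(c)$ for at most $e^{\delta N}$ periodic orbits $c$ with $|c|\le N$.
\end{lemma}

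\begin{proof}
There is $h$ such that $\O(e^{hN})$ orbits have $|c|\le N$. Set $B=2h+2$. Fix $\delta>0$ and an orbit $c$ with $|c|\leq N$. We will show that, if $N$ is large in terms of $\delta$, the Gaussian variable $\ell_\rho(c')-\ell_\rho(c)$ has standard deviation at least $e^{-N}$ for all but $e^{3\delta N}$ of the orbits $c'$ with $|c'|\le N$. For such a pair, the two periods are within $e^{-BN}$ with probability at most $e^{(1-B)N}$. The lemma then follows by summing over pairs and applying the Borel--Cantelli lemma.

Let $\mu$ be the time measure on $c$, of mass at most $N$. For a small fixed $\epsilon_0$, let $B_m(z)$ be the set of points whose $X_0$-orbit stays within $\epsilon_0$ of that of $z$ for times in $[0,m]$. Fix a large $m_0$. Call $z$ \emph{popular} if $\mu(B_m(z))>N/m^3$ for some integer $m\in[m_0,\sqrt N]$.

\textbf{Orbits made of popular points.} By a packing argument, the points that satisfy the inequality for a given $m$ are covered by at most $m^3$ sets defined like $B_m(z)$ with $2\epsilon_0$ in place of $\epsilon_0$. An orbit made of popular points can be cut into consecutive arcs of lengths $m_1,m_2,\dots$, each starting in one of these sets, until the total length exceeds $N$. For $m_0$ large, the number of such codes is at most
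\[
e^{\delta(N+\sqrt N)}\sum_{r\ge0}\Big(\sum_{m\ge m_0}m^3e^{-\delta m}\Big)^r\le 2e^{2\delta N}.
\]
By expansivity, an orbit with $|c'|\le N$ is determined by its code and by its period up to $\epsilon_0$. So there are at most $e^{3\delta N}$ such orbits.

\textbf{Other orbits.} Let $z\in c'$ not be popular. Use a finite family of $\G^s$ flow boxes, each contained in some set $\{\chi_i=1\}$, and pick one with $z$ well inside. Let $y\in\R^{n-1}$ be its transverse coordinate, and let $y_1,y_2,\dots$ be the positions of the strands of $c$ in the box. For a large constant $L$, each strand with $|y_j-y(z)|\le e^{-Lm}$ contributes a fixed amount to $\mu(B_m(z))$. There are thus at most $CN/m^3$ of them when $m_0\le m\le\sqrt N$, and none when $m=\lfloor\sqrt N\rfloor$. With $\eta=e^{-Lm_0}$ and $J=\{j:|y_j-y(z)|\le\eta\}$, summation over $m$ gives
\[
\#J\le CN/m_0^3,\qquad \sum_{j\in J}\log|y_j-y(z)|^{-1}\le CN/m_0^2 .
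\]
Set
\[
f=\chi\cdot\prod_{j\in J}|y-y_j|^2 .
\]
Here $\chi\ge0$ is a $\G^{s'}$ function of the flow box coordinates, supported in $\{|y-y(z)|<\eta\}$ and equal to $1$ on a fixed length of the strand of $z$. Then $\ell_f(c)=0$ and $\ell_f(c')\ge C^{-1}e^{-CN/m_0^2}$.

In the chart $\kappa_i$, the norm $\|f\|=\sum_\alpha R^{-|\alpha|}\alpha!^{-s}\sup|\partial^\alpha f|$ is submultiplicative. For a value of $R$ that depends only on the flow boxes, we get $\|f\|\le C(m_0)e^{CN/m_0^3}$. Given $\epsilon>0$, we thus have $\ell_f(c')-\ell_f(c)\ge e^{-\epsilon N}\|f\|$ for $m_0$ and then $N$ large.

Expand $f=\chi_if$ in Fourier series. The coefficient of frequency $m\in\Z^n$ is at most $C\|f\|e^{-|m|^{1/s}/C}$. For a suitable $C'$, the frequencies with $|m|^{1/s}\ge C'\epsilon N$ therefore contribute less than half of $\ell_f(c')-\ell_f(c)$. One of the remaining frequencies gives an index $p$ with $|\ell_{e_p}(c')-\ell_{e_p}(c)|\ge e^{-C''\epsilon N}$. The constant $C''$ does not depend on $\epsilon$, so we may take $\epsilon=1/C''$.
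\end{proof}

\section{Differentiating an asymptotic expansion}

\begin{proof}[Proof of Proposition \ref{prop:diff}]
The set where the implication fails is a Suslin set. By (F), it is enough to consider the functions $\rho+tf$, for $t$ in a compact interval $J$ on which they are positive, and for which the conclusion of Lemma \ref{lem:cluster} holds. For a sequence $\mathbf c=(c_k)$ write
\[
x_k(t,\mathbf c)=\ell_{\rho+tf}(c_k)-qk\,\ell_{\rho+tf}(\gamma).
\]
This is an affine function of $t$, with slope $I_k(\mathbf c)=\ell_f(c_k)-qk\,\ell_f(\gamma)$.

Fix an integer $K$ and set $b=BK$. Fix an integer $A\ge10b$, and set $D=\dim\E_A$ and $\delta=b/(10DK)$. Fix finally an integer $k_0\geq2$. We call $(t,\mathbf c)$ \emph{admissible} if the bound of Lemma \ref{lem:cluster} holds for $\rho+tf$, this $\delta$ and all $N\ge Kk_0$, and if there is $p\in\E_A$ with
\[
|c_k|\le Kk,\qquad|x_k(t,\mathbf c)-p_k|\le k_0e^{-Ak}\qquad\text{for }k\ge k_0 .
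\]
If $x(t,\mathbf c)\in\E$, then there is $K$ such that $(t,\mathbf c)$ is admissible for every $A$ and some $k_0$. Constants may now depend on $K,A,k_0$. The space $\E_A$ is the kernel of $Q(S)$, where $S$ is the shift and $Q$ is a polynomial of degree $D$ with simple roots in the closed unit disc. Hence
\begin{equation}\label{eq:extrap}
|p_{j}|\le C\max_{0\le i<D}|p_{k+i}|\qquad\text{for }p\in\E_A\text{ and } j\ge k .
\end{equation}

Call $W_k=(c_k,\dots,c_{k+D-1})$ the window of $\mathbf c$ at $k$. We claim that admissible pairs have at most $Ce^{3bk}$ distinct windows at $k$.

Cover $J$ by $Ce^{2bk}$ intervals of length $e^{-2bk}$, and fix one of them. Set $m_0=k$ and $m_{i+1}=\lceil m_i/2\rceil$, stopping at the first term that is at most $2k_0$. There are boundedly many windows at that last index. Let $(t,\mathbf c)$ and $(t',\mathbf c')$ be admissible, with $t,t'$ in our interval and the same window at $m_{i+1}$. On this window, the associated sequences $p$ and $p'$ differ by at most $C(m_ie^{-2bk}+e^{-Am_i/2})$. By \eqref{eq:extrap} the same bound holds at later indices, so that
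\[
|\ell_{\rho+tf}(c_j')-\ell_{\rho+tf}(c_j)|\le Cm_ie^{-2bm_i}\qquad\text{for }m_i\le j<m_i+D .
\]
Keep $(t,\mathbf c)$ fixed and apply the cluster bound with $N=K(m_i+D)$. It leaves at most $Ce^{\delta Km_i}$ possibilities for each $c'_j$. Our interval therefore carries at most $C^{\log k}\exp(\delta KD\sum_im_i)\le Ce^{bk}$ windows at $k$, which proves the claim.

To each window at $k$, attach the set of $t$ for which it occurs in an admissible pair. The union of those sets whose diameter is at most $e^{-4bk}$ has outer measure at most $Ce^{-bk}$. By the Borel--Cantelli lemma, almost every $t$ lies in this union for only finitely many $k$.

Let $(t,\mathbf c)$ be admissible, with such a $t$. For $k$ large there is an admissible pair $(t',\mathbf c')$ with the same window at $k$ and $|t-t'|\ge e^{-4bk}/2$. Both $(Q(S)x(t,\mathbf c))_k$ and $(Q(S)x(t',\mathbf c'))_k$ are $\O(e^{-Ak})$. Subtracting them gives
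\[
(Q(S)I(\mathbf c))_k=\O\big(e^{-(A-4b)k}\big).
\]
Solving this recurrence, we find that $I(\mathbf c)$ agrees with an element of $\E_A$ up to $\O(ke^{-(A-4b)k})$. There are countably many choices of $K,A,k_0$, and $b$ does not depend on $A$. Letting $A$ tend to infinity, we get $I(\mathbf c)\in\E$.
\end{proof}

\chapter{Homoclinic orbits}\label{ch:local}

In this chapter we encode the homoclinic orbits of $\gamma$ by a set $\Hh(X)$ of triples, made of two vectors and a time. We then show that the periods reveal these triples.

\begin{prop}\label{prop:local}
Let $X_0$ be non-degenerate along $\gamma$. For almost every positive $\rho$, and for every $Y$ satisfying the assumptions of Theorem \ref{thm:periods}, there are linearizing coordinates along $\gamma'$ in which $\Hh(Y)\subset\Hh(X_0/\rho)$.
\end{prop}

\section{Normal form and expansion of periods}

Let $X$ generate a $\mathcal C^\infty$ Anosov flow $\varphi_t$, and let $\gamma$ be a primitive periodic orbit of period $T$. Write $\mathcal P_\gamma=P_u\oplus P_s$ for the expanding and contracting parts. Let $\nu_1,\dots,\nu_{n-1}$ be the eigenvalues of $P_u^{-1}$ and of $P_s$. We call an index $j$ unstable or stable accordingly. Assume that
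\begin{equation}\label{eq:indep}
\nu^\alpha\ne1\qquad\text{for all }\alpha\in\Z^{n-1}\setminus\{0\}.
\end{equation}
Then two distinct $\nu_j$ have the same modulus only if they are complex conjugates. Reversing time in $X$ and $Y$ does not affect our statements. We may thus assume that $\vartheta=\max|\nu_j|$ equals $|\nu_1|$ and that the index $1$ is unstable.

By Sternberg's theorem \cite{St}, a smooth germ with a hyperbolic fixed point and no resonance between its eigenvalues is smoothly linearizable. So a Poincar\'e section $\Sigma$ has coordinates $(x,y)$ in which the return map is $(P_ux,P_sy)$.

We can also make the return time $r$ constant. Indeed, for generic $\lambda$, the germ $(x,y,w)\mapsto(P_ux,P_sy,e^{\lambda r(x,y)}w)$ has no resonance. Linearize it by a map tangent to the identity, and let $e^{\lambda u}$ be the $w$-derivative of the last component of this map at $w=0$. Then $u\circ\mathcal P_\gamma+r=T+u$, and it remains to move $\Sigma$ along the flow by the time $-u$.

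The two axes of $\Sigma$ now extend to parametrizations $\iota^u,\iota^s$ of the strong unstable and strong stable manifolds of a point of $\gamma$, with
\begin{equation}\label{eq:iota}
\varphi_T\circ\iota^u=\iota^u\circ P_u,\qquad\varphi_T\circ\iota^s=\iota^s\circ P_s .
\end{equation}
We define
\[
\Hh(X)=\{(b,a,\tau):\ b\ne0,\ \varphi_\tau(\iota^u(b))=\iota^s(a)\}.
\]
An element $v=(b(v),a(v),\tau(v))$ is a homoclinic orbit with a marked exit point and a marked entry point. The other markings of the same orbit are $(P_u^{-i}b,P_s^ja,\tau+(i+j)T)$ for $i,j\in\Z$. We write $x_j,b_j$ (for $j$ unstable) and $y_j,a_j$ (for $j$ stable) for coordinates in complex eigenbases.

For the time changes $X_0/\rho$ we use a single linearization, transported along the orbits. Then the pairs $(b,a)$ do not depend on $\rho$. Only $T$ and $\tau$ do.

\begin{definition}\label{def:nd}
We say that $X$ is \emph{non-degenerate along $\gamma$} if \eqref{eq:indep} holds and all the coordinates $b_j(v)$ and $a_j(v)$, for $v\in\Hh(X)$, are non-zero.
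\end{definition}

\begin{prop}\label{prop:generic}
Non-degeneracy holds on a residual set of transitive Anosov vector fields, in the $\mathcal C^\infty$ topology and in each of the usual Banach spaces of $\G^s$ vector fields.
\end{prop}

\begin{proof}
These spaces contain vector fields of class $\G^{s'}$ with small support and any prescribed finite jet at a point. Follow one periodic orbit $\gamma$ under perturbation. As in the Kupka--Smale theorem, its Poincar\'e map can be perturbed arbitrarily, so each relation $\nu^\alpha=1$ fails on an open dense set.

Linearizing $P_u^{-1}$ and $P_s$ separately, on the unstable and stable manifolds, requires only finitely many non-resonance conditions. On the open dense set where these hold, $\iota^u$ and $\iota^s$ depend continuously on the vector field. Each of the countably many homoclinic orbits persists, and the condition that its coordinates be non-zero is open. It is also dense, since a perturbation supported near one point of that orbit moves $b$ and $a$ in any direction without changing the flow near $\gamma$.
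\end{proof}

Let $v=(b,a,\tau)\in\Hh(X)$. Changing the marking only shifts the integers $k_i$ below, so we may think of $b$ and $a$ as small. The flow along $v$ induces a map $G_v$ from a neighbourhood of $(b,0)$ in $\Sigma$ to a neighbourhood of $(0,a)$. It sends $\{y=0\}$ to a manifold transverse to $\{x=0\}$. Let $\tau+g^u_v(x)$ be the transition time of the point of $\{y=0\}$ whose image has first coordinate $x$. Let $\tau+g_v^s(y)$ be the transition time of the point with second coordinate $y$ whose image lies in $\{x=0\}$. We set
\[
\beta_j(v)=\begin{cases}\partial_{x_j}g^u_v(0)&j\text{ unstable},\\ \partial_{y_j}g^s_v(0)&j\text{ stable},\end{cases}
\qquad
\kappa(v)=\frac{\partial_{x_1}^2g_v^u(0)}{\beta_1(v)^2}.
\]
When it is defined, $\kappa(v)$ does not depend on the marking.

\begin{lemma}\label{lem:expansion}
Let $v_1,\dots,v_m\in\Hh(X)$, with indices read modulo $m$. If $\underline k=\min k_i$ is large, there is a unique periodic orbit $v_1\gamma^{k_1}\cdots v_m\gamma^{k_m}$ that follows each $v_i$ and then turns $k_i$ times around $\gamma$. After $v_i$, it enters $\Sigma$ at the point
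\begin{equation}\label{eq:entry}
x=P_u^{-k_i}\big(b(v_{i+1})+\O(\vartheta^{\underline k})\big),\qquad y=a(v_i)+\O(\vartheta^{\underline k}).
\end{equation}
Its period is $T\sum k_i+F\big((\nu_j^{k_i})_{i,j}\big)$, where $F$ is smooth near $0$ and $F(0)=\sum\tau(v_i)$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item The period of $v\gamma^k$, minus $kT$, belongs to $\E$. The coefficient of $\nu_j^k$ is $\beta_j(v)b_j(v)$ if $j$ is unstable and $\beta_j(v)a_j(v)$ if $j$ is stable.
\item The period of $v_1\gamma^{k+q}v_2\gamma^{3k-q}$, minus $4kT$, belongs to $\E$. The coefficient of $\nu_j^k$ is $\nu_j^q\beta_j(v_1)b_j(v_2)$ if $j$ is unstable and $\nu_j^q\beta_j(v_2)a_j(v_1)$ if $j$ is stable. If $\beta_1(v_1)\neq0$, the coefficient of $\nu_1^{2k}$ is $\kappa(v_1)/2$ times the square of the coefficient of $\nu_1^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $U_i=P_u^{-k_i}$ and $V_i=P_s^{k_i}$. The $i$-th passage near $\gamma$ goes from a point $(U_i\xi_i,\eta_i)$ to $(\xi_i,V_i\eta_i)$ in time $k_iT$. The orbit closes up if
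\[
G_{v_i}(\xi_{i-1},V_{i-1}\eta_{i-1})=(U_i\xi_i,\eta_i)\qquad\text{for all }i .
\]
Treat the eigenvalues of the $U_i$ and $V_i$ as small parameters. When they vanish, $\xi_i=b(v_{i+1})$ and $\eta_i=a(v_i)$ is a solution, non-degenerate by transversality. The implicit function theorem gives the orbit, \eqref{eq:entry} and the function $F$, which is the sum of the transition times.

Let $m=2$. If only $U_1$ is non-zero, then $\xi_1=b(v_2)$ and $F-F(0)=g^u_{v_1}(U_1b(v_2))$. If only $V_1$ is non-zero, then $F-F(0)=g^s_{v_2}(V_1a(v_1))$. For $m=1$ the same formulas hold to first order. By \eqref{eq:indep}, distinct monomials in the $\nu_j$ take distinct values. So (i) and (ii) follow from Taylor's formula.
\end{proof}

\begin{remark}\label{rem:pattern}
Suppose that a sequence of periodic orbits, with periods tending to infinity, spends a bounded time outside each neighbourhood of $\gamma$. Then a subsequence either consists of iterates of $\gamma$, or has the form $v_1\gamma^{k_1}\cdots v_m\gamma^{k_m}$ with the $v_i$ fixed and all $k_i\to\infty$. Indeed, there are boundedly many excursions out of an isolating neighbourhood of $\gamma$, each of bounded length. After extraction they converge, and the limit orbits are asymptotic to $\gamma$ in both directions.
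\end{remark}

\begin{remark}\label{rem:probe}
Let $v$ be one of finitely many distinct homoclinic orbits of $X_0$. Take a test function supported near one point of $v$, away from $\gamma$ and from the other orbits of the family. Its integral along the strand that enters $\Sigma$ at $(x,y)$ is a smooth function of $(x,y)$, and we can prescribe the $2$-jet of this function at $(0,a(v))$. We call such a test function a \emph{probe}.

Adding a probe to $\rho$ changes $\tau(v)$ and the $2$-jet of $g_v^u$ or $g_v^s$ arbitrarily, and does not affect $T$ or the other orbits of the family. By (F), the following therefore hold almost surely for $X=X_0/\rho$. The number $T$ and the numbers $\tau(v)$, with one marking chosen on each homoclinic orbit, are independent over $\Q$. All the $\beta_j(v)$ are non-zero. The function $\kappa$ takes distinct values on distinct orbits.
\end{remark}

\section{Recognizing the homoclinic orbits}

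\begin{proof}[Proof of Proposition \ref{prop:local}]
We assume that $\rho$ has the properties of Remark \ref{rem:probe} and independent primitive periods. We also assume that Proposition \ref{prop:diff} holds for $q=1$ and $q=4$ and for the countably many test functions used below, which depend only on $X_0$. Let $\sigma$ be the period-preserving bijection from the periodic orbits of $Y$ to those of $X=X_0/\rho$. The orbit $\gamma'$ has the same $T,P_u,P_s$ as $\gamma$, so Lemma \ref{lem:expansion} applies to $Y$ with the same space $\E$.

\textbf{Step 1: shape of the images.} Let $w,w_1,w_2\in\Hh(Y)$, and let $c_k$ be either $\sigma(w\gamma'^k)$ or $\sigma(w_1\gamma'^kw_2\gamma'^{3k})$. By Proposition \ref{prop:diff}, we have $(\ell_f(c_k))_k\in\E$ for each of our test functions $f$ that vanishes on $\gamma$. Elements of $\E$ are bounded. Using non-negative functions that vanish near $\gamma$, we see that Remark \ref{rem:pattern} applies to $(c_k)$, which contains no iterate of $\gamma$.

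Along any subsequence given by that remark, $\sum\tau(v_i)$ is congruent modulo $T$ to $\tau(w)$, or to $\tau(w_1)+\tau(w_2)$. By independence, this determines the orbits $v_1,\dots,v_m$ up to order. So for all large $k$ we can write $c_k=v_1\gamma^{k_1}\cdots v_m\gamma^{k_m}$, where only the order of the $v_i$ and the $k_i$ depend on $k$, and $\underline k\to\infty$.

For each orbit $v$ among the $v_i$, combine two probes to get a complex-valued one with $1$-jet $x_1$. By \eqref{eq:entry}, its integral on $c_k$ is
\begin{equation}\label{eq:probe}
L_k(v)=\sum_{i:\,v_i=v}\nu_1^{k_i}\,b_1(v_{i+1})+\O(\vartheta^{2\underline k}).
\end{equation}
This sequence lies in $\E$ and tends to $0$. Hence
\begin{equation}\label{eq:lead}
L_k(v)=\alpha\nu_1^k+\alpha'\bar\nu_1^k+o(\vartheta^k),
\end{equation}
where we take $\alpha'=0$ if $\nu_1$ is real. When $m\le2$, non-degeneracy shows that $\max_v|L_k(v)|$ is comparable to $\vartheta^{\underline k}$. Indeed, if $v_1=v_2$ then $|\nu_1^{k_1}+\nu_1^{k_2}|\ge(1-\vartheta)\vartheta^{\underline k}$. Consequently
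\begin{equation}\label{eq:gap}
\underline k\ge k-C\qquad\text{when }m\le 2 .
\end{equation}

\textbf{Step 2: one excursion.} Let $c_k=\sigma(w\gamma'^k)$, so that $\sum k_i=k+\O(1)$. Add up probes with $2$-jet $|x_1|^2$ for all the orbits $v_i$. The resulting integral is comparable to $\vartheta^{2\underline k}$. It lies in $\E$ and tends to $0$, so it is $\O(\vartheta^k)$. This gives $\underline k\ge k/2-C$, hence $m\le2$, and then $m=1$ by \eqref{eq:gap}.

We may therefore choose $\Theta w\in\Hh(X)$ such that $\tau(\Theta w)=\tau(w)$ and $\sigma(w\gamma'^k)=(\Theta w)\gamma^k$ for large $k$. It is determined up to replacing $(b,a)$ by $(P_u^{-i}b,P_s^{-i}a)$. Lemma \ref{lem:expansion}(i) gives, for $j$ unstable and $j$ stable respectively,
\begin{equation}\label{eq:one}
\beta_j(w)b_j(w)=\beta_j(\Theta w)b_j(\Theta w),\qquad\beta_j(w)a_j(w)=\beta_j(\Theta w)a_j(\Theta w).
\end{equation}
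In particular, all these factors are non-zero.

\textbf{Step 3: two excursions.} Let $c_k=\sigma(w_1\gamma'^kw_2\gamma'^{3k})$. By Step 1 and independence, $c_k=v_1\gamma^{k_1}v_2\gamma^{k_2}$ with $v_i=\Theta w_i$ and $k_1+k_2=4k$.

Consider the period minus $4kT+\tau(w_1)+\tau(w_2)$. Computed for $X$, it is $\O(\vartheta^{\underline k})$. Computed for $Y$, it is $\operatorname{Re}(\beta\nu_1^k)+o(\vartheta^k)$ with $\beta\ne0$. So $\underline k\le k+C$ for infinitely many $k$, and $(\alpha,\alpha')\ne0$ in \eqref{eq:lead} for some $v$.

By \eqref{eq:probe} and \eqref{eq:gap}, the sequence $\nu_1^{-k}L_k(v)$ has only countably many limit points, since the larger of $k_1,k_2$ is at least $2k$ and its term tends to $0$. If $\nu_1$ is not real, then $\bar\nu_1/\nu_1$ is not a root of unity, and this forces $\alpha'=0$. So $\nu_1^{-k}L_k(v)$ has a non-zero limit. We conclude that there is $q\in\Z$ such that, for all large $k$,
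\[
c_k=v_1\gamma^{k+q}v_2\gamma^{3k-q}\qquad\text{or, for all large $k$,}\qquad c_k=v_2\gamma^{k+q}v_1\gamma^{3k-q}.
\]
If $v_1$ and $v_2$ are markings of the same orbit, the second form can be rewritten as the first.

Compare the coefficients of $\nu_1^k$ and $\nu_1^{2k}$ using Lemma \ref{lem:expansion}(ii). In the first case we get $\kappa(w_1)=\kappa(v_1)$, and in the second $\kappa(w_1)=\kappa(v_2)$. Taking $w_2=w_1$ shows that $\kappa(w_1)=\kappa(v_1)$ always holds. The second case thus forces $v_1$ and $v_2$ to be the same orbit, and we may always use the first form. With $q=q(w_1,w_2)$, we obtain, for $j$ unstable and $j$ stable respectively,
\begin{equation}\label{eq:two}
\begin{split}
\beta_j(w_1)b_j(w_2)&=\nu_j^q\,\beta_j(\Theta w_1)b_j(\Theta w_2),\\
\beta_j(w_2)a_j(w_1)&=\nu_j^q\,\beta_j(\Theta w_2)a_j(\Theta w_1).
\end{split}
\end{equation}

\textbf{Step 4: coordinates.} Fix $w_1$ and let $w_2$ vary in the first line of \eqref{eq:two}. Using the freedom in the choice of $\Theta$, we can arrange that $b_j(\Theta w)=d_jb_j(w)$ for all $w$, with constants $d_j\neq0$. By \eqref{eq:one}, we then have $\beta_j(w)=d_j\beta_j(\Theta w)$ for $j$ unstable. Hence $q(w_1,w_2)=0$ for all pairs. The second line of \eqref{eq:two} now gives constants $d_j\neq0$ such that $a_j(\Theta w)=d_ja_j(w)$ for $j$ stable.

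The $d_j$ define real linear maps that commute with $P_u$ and $P_s$. After composing the coordinates along $\gamma'$ with them, we have $\Theta w=w$ for every $w\in\Hh(Y)$.
\end{proof}

\chapter{Construction of the conjugacy}\label{ch:global}

By a \emph{model} for a positive function $\rho$ we mean a triple $(Y,\iota^u,\iota^s)$ as follows. The field $Y$ satisfies the assumptions of Theorem \ref{thm:periods} for $X=X_0/\rho$. The maps $\iota^u,\iota^s$ parametrize the strong unstable and strong stable manifolds of a point of $\gamma'$ and satisfy \eqref{eq:iota}. Finally, $\Hh(Y)\subset\Hh(X)$. We write $\varphi'_t$ for the flow of $Y$, and $\iota^{u}_X,\iota^s_X$ for the parametrizations of $X$. By Proposition \ref{prop:local}, Theorem \ref{thm:periods} reduces to the following statement.

\begin{prop}\label{prop:global}
For almost every positive $\rho$, every model for $\rho$ is $\mathcal C^\infty$ conjugate to $X_0/\rho$.
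\end{prop}

A model comes with two maps,
\[
\Psi^u(\varphi'_t\iota^u(x))=\varphi_t\iota^u_X(x),\qquad\Psi^s(\varphi'_t\iota^s(y))=\varphi_t\iota^s_X(y).
\]
They are diffeomorphisms from the weak unstable and weak stable manifolds of $\gamma'$ onto those of $\gamma$. They conjugate the flows and preserve the strong leaves. Since $\Hh(Y)\subset\Hh(X)$, they agree at homoclinic points, where we denote their common value by $\Psi$. Our task is to extend $\Psi$ to $M'$.

Let $W_0^u$ be a compact backward invariant neighbourhood of $\gamma'$ in its weak unstable manifold. Let $W_0^s$ be a compact forward invariant one in its weak stable manifold. We set
\[
m^-(z)=\inf\{t\ge0:\varphi'_{-t}z\in W_0^u\},\qquad m^+(z)=\inf\{t\ge0:\varphi'_tz\in W_0^s\}.
\]
The function $m^-$ varies by at most a constant $C_0$ on unit strong unstable discs, and so does $m^+$ on unit weak stable discs. Let $\lambda>0$ be a lower bound for the rates of expansion and contraction. Weak leaves are dense, by transitivity. Pulling back by the flow, we get:
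\begin{itemize}
\item[(D)] each strong unstable disc of radius $Ce^{-\lambda m}$ contains a point with $m^+\le m$, and each strong stable disc of that radius contains a point with $m^-\le m$.
\end{itemize}
We use the same notation for $X$.

\section{Three lemmas on Anosov flows}

The first lemma is a rescaling estimate in the spirit of Yomdin \cite{Yo}. Let $\mathcal F_t$ be a smooth local flow on a fibre bundle over $M'$, covering $\varphi'_t$. We work in a compact part of the bundle, embedded in a Euclidean space. We denote by $\nabla$ differentiation along strong unstable leaves.

\begin{lemma}\label{lem:smooth}
For every large $r$ there are an arbitrarily large $t_0$ and an $\eta>0$ with the following property. Let $v$ be a section over the strong unstable disc of radius $\epsilon\le1$ centred at $z$. Assume that its image has diameter at most $\eta$ and that $|\nabla^rv|\le K$, with $K\ge\epsilon^{-r}$. Then $\tilde v=\mathcal F_{t_0}\circ v\circ\varphi'_{-t_0}$ satisfies $|\nabla^r\tilde v(\varphi'_{t_0}z)|\le K$. The constants are uniform for $\mathcal F$ in a $\mathcal C^\infty$ bounded family.
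\end{lemma}

\begin{proof}
We have $|\mathrm d\mathcal F_t|\le Ce^{Lt}$ for some $L$. Take $r>L/\lambda$. In the chain rule for $\nabla^r\tilde v$, the term that contains $\nabla^rv$ is at most $C_re^{(L-r\lambda)t_0}K$. This is less than $K/2$ for $t_0$ large.

Each other term is a product of $l\ge1$ derivatives $\nabla^{j_i}v$, with $1\le j_i<r$ and $J=\sum j_i\le r$, times a coefficient bounded in terms of $t_0$. By interpolation, $|\nabla^jv|\le C\eta^{1-j/r}K^{j/r}$. The product is therefore at most $C\eta^{l-J/r}K\le C\eta^{1/r}K$, and it remains to take $\eta$ small.
\end{proof}

The second lemma is a version of Journ\'e's lemma \cite{Jo} for a finite grid. Consider a family of unit strong unstable discs, the \emph{rows}, and a family of unit weak stable discs, the \emph{columns}. Assume that the centres of each family are $\delta$-dense in $M'$. Each disc carries a function of $\mathcal C^r$ norm at most $K$, and these functions agree wherever a row meets a column.

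\begin{lemma}\label{lem:journe}
Let $f^u$ and $f^s$ be functions of $\mathcal C^r$ norm at most $K$ on the unit strong unstable and weak stable discs centred at a point $z$. Assume that $f^u$ agrees with the functions on the columns, and $f^s$ with those on the rows, at all intersection points. Then $|f^u(z)-f^s(z)|\le C\delta^{r-1/2}$, where $C$ depends only on $r$, $K$ and the flow.
\end{lemma}

\begin{proof}
Write $f$ for the function on the union of the rows and columns. Take coordinates centred at $z$ in which the two tangent spaces at $z$ are coordinate planes, and let $Q_a$ be the cube of size $a$. We claim that there are $\theta,a_0,\epsilon>0$ with the following property. Let $\delta/\epsilon\le a\le a_0$ and $K'\ge K$. Let $P$ be a polynomial of degree less than $r$, with coefficients at most $K'$, such that $|f-P|\le K'a^{r-1/2}$ in $Q_a$. Then there is a polynomial $P'$ of degree less than $r$ such that $|f-P'|\le K'(\theta a)^{r-1/2}$ in $Q_{\theta a}$, and the coefficients of $P'-P$ are at most $CK'a^{1/2}$.

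To see this, consider $F(\xi)=(f-P)(a\xi)/(K'a^{r-1/2})$ on the rescaled grid. It is bounded by $1$. Its derivatives of order $r$ along the discs are $\O(a^{1/2})$, so it is uniformly Lipschitz along them. As $a$ and $\delta/a$ tend to $0$, the rescaled discs tend to planes parallel to the coordinate planes, and they become dense. So every sequence of such functions $F$ has a subsequence that converges uniformly in $Q_{1/2}$. The limit is polynomial of degree less than $r$ in each of the two groups of variables. It is thus a polynomial, with bounded degree and bounded coefficients. In $Q_\theta$, it differs from its Taylor polynomial of degree $r-1$ by at most $C\theta^r$. Choosing $\theta$ with $C\theta^r\le\theta^{r-1/2}/2$ proves the claim, by contradiction.

Start from $P=0$ and $K'=Ka_0^{1/2-r}$ at the scale $a_0$, and iterate. If $a_0$ is small, the coefficients remain at most $K'$. We reach a scale $a$ comparable to $\delta/\epsilon$ and a polynomial $P$ with $|f-P|\le Ca^{r-1/2}$ in $Q_a$.

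On its disc, $f^u-P$ has bounded $\mathcal C^r$ norm. It is $\O(a^{r-1/2})$ at the intersections with the columns, which are $C\epsilon a$-dense in $Q_a$. For $\epsilon$ small, polynomial interpolation gives $|f^u(z)-P(z)|\le Ca^{r-1/2}$. The same holds for $f^s$.
\end{proof}

The third lemma follows an argument of Ma\~n\'e \cite{Ma}. We state it for the flow of $X$.

\begin{lemma}\label{lem:avoid}
For every small $\epsilon_1>0$ there is $\delta>0$ with the following property. Let $U\subset M$ be an open ball of radius $\delta$. Every path in a strong unstable leaf whose endpoints are at distance at least $\epsilon_1$ in the leaf contains a point $y$ such that $\varphi_ty\notin U$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Fix a large $t_1$, and let $D$ be the strong unstable disc of radius $\epsilon_1$ about the starting point of the path. The points of $D$ that visit $U$ before time $t_1$ are within $C(t_1)\delta$ of an orbit segment of length $t_1$. They are therefore covered by $Ct_1$ discs of radius $C(t_1)\delta$. For $\delta$ small, some annulus of width $\epsilon_1/(Ct_1)$ concentric with $D$ misses these discs.

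A subpath crosses this annulus. At time $t_1$, its endpoints are at distance at least $e^{\lambda t_1}\epsilon_1/(Ct_1)\ge\epsilon_1$. We repeat the argument and take $y$ in the intersection of the nested subpaths.
\end{proof}

\section{The marking is locally constant}

Let $(Y,\iota^u,\iota^s)$ be a model for $\rho$. Let $(Y_j,\iota^u_j,\iota_j^s)$ be models for functions $\rho_j$, on the same manifold $M'$. Assume that all these objects converge to $\rho,Y,\iota^u,\iota^s$, in $\mathcal C^\infty$ on compact sets. For large $j$, structural stability gives a H\"older homeomorphism $h_j$, tending to the identity, that maps orbits of $Y$ to orbits of $Y_j$. It continues each $(b,a,\tau)\in\Hh(Y)$ to an element $(b^{(j)},a^{(j)},\tau^{(j)})$ of $\Hh(Y_j)$, compatibly with changes of marking. For bounded $b$ and $a$, the differences $b^{(j)}-b$ and $a^{(j)}-a$ tend to $0$ uniformly.

\begin{prop}\label{prop:stable}
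For $j$ large, we have $b^{(j)}=b$ and $a^{(j)}=a$ for every element of $\Hh(Y)$.
\end{prop}

\begin{proof}
Call a homoclinic orbit of $Y$ \emph{matched} if these equalities hold. Define its \emph{length} as the minimum of $m^-+m^+$ along it. We use markings with $b$ and $a$ in fixed compact annuli.

\textbf{Separation.} Both $(b,a)$ and $(b^{(j)},a^{(j)})$ come from homoclinic orbits of $X_0$. If $b^{(j)}=b$, these two orbits coincide, so $a^{(j)}\in P_s^{\Z}a$, and $a^{(j)}=a$ for $j$ large. Moreover, there is $L$ such that, for an orbit of length at most $N\geq1$,
\begin{equation}\label{eq:sep}
|b^{(j)}-b|\le e^{-LN}\quad\Longrightarrow\quad b^{(j)}=b .
\end{equation}
Indeed, the times $\tau$ and $\tau^{(j)}$ are $\O(N)$, and they are also the times of the corresponding orbits of $X_0/\rho$ and $X_0/\rho_j$. So both $X_0$-orbits reach a fixed compact piece of the weak stable manifold of $\gamma$ in time $\O(N)$. At that time they lie on a very small unstable disc, which meets this piece at most once.

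There are finitely many orbits of length at most a given $N_0$. By \eqref{eq:sep}, they are all matched for $j$ large. We will show that if all orbits of length at most $N\ge N_0$ are matched, then so are those of length at most $N+1$. The thresholds for $N_0$ and $j$ will not depend on $N$.

\textbf{Three invariant sections.} Let $E$ be a smooth complement of $\R Y$ in $TM'$, and identify small balls in its fibres with discs transverse to $Y$. The holonomy of $Y_j$ between these discs is a smooth local flow $\mathcal F_t$ on $E$. It covers $\varphi'_t$, is hyperbolic in the fibres, and is bounded in $\mathcal C^\infty$ as $j$ varies. The map $h_j$ is given by an invariant section $v$, and $\sup|v|\to0$ as $j\to\infty$.

Define a section $v^u$ near $W_0^u$, in the weak unstable manifold of $\gamma'$, as follows. At the point $\varphi'_t\iota^u(x)$ with $0\le t\le T$, it is the nearby point of the transverse disc on the $Y_j$-orbit of $\iota_j^u(x)$. This section is invariant and tends to $0$ in $\mathcal C^\infty$. We extend it by invariance for as long as it stays small. We define $v^s$ likewise. Along a matched orbit, $v^u$ and $v^s$ equal $v$ wherever they are defined.

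Fix a large $r$ with $\lambda(r-1/2)/4>L$. Take $t_0>C_0+1$ and $\eta$ from Lemma \ref{lem:smooth}. Choose $\epsilon,\eta'>0$ so that a section bounded by $\eta'$ lies in the domain of $\mathcal F_{t}$ for $|t|\le t_0$, and maps discs of radius $\epsilon$ to sets of diameter at most $\eta$. Let $K\ge\epsilon^{-r}$ be large.

\textbf{Bounds on $v^u$ and $v^s$.} We claim that $v^u$ is defined on $\{m^-\le m\}$ for $m\le 2N/3$, and satisfies there
\[
|v^u|\le\eta',\qquad|\nabla^rv^u|\le K .
\]
For $j$ large, this holds when $m\le C_0$. Assume it for some $m\ge C_0$. Then $v^u$ is defined on $\{m^-\le m+t_0\}$, with $|\nabla v^u|\le C(K)$. Lemma \ref{lem:smooth} gives $|\nabla^rv^u|\le K$ on $\{m^-\le m+1\}$.

By (D), each point of this last set is within $Ce^{-\lambda N/4}$, along its leaf, of a point with $m^+\le N/4$. That point lies on an orbit of length at most $N$, which is matched. Hence $|v^u|\le\sup|v|+C(K)e^{-\lambda N/4}\le\eta'$, if $N_0$ and $j$ are large. The claim follows by induction on $m$.

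In the same way, $v^s$ is small and bounded in $\mathcal C^r$ along strong stable leaves on $\{m^+\le2N/3\}$. By invariance, it is also bounded in $\mathcal C^r$ along weak stable leaves.

\textbf{Inductive step.} On an orbit of length at most $N+1$, choose a point $z$ with $m^\pm(z)\le N/2+1$. Take as rows the unit discs centred at points with $m^-\le N/4$, carrying $v^u$. Take as columns those centred at points with $m^+\le N/4$, carrying $v^s$. By (D), we may take $\delta=Ce^{-\lambda N/4}$. All the intersections that appear in Lemma \ref{lem:journe} lie on orbits of length at most $3N/4+C\le N$, which are matched. The lemma gives
\[
|v^u(z)-v^s(z)|\le Ce^{-\lambda(r-1/2)N/4}.
\]
The backward orbit of $v^u(z)$ under $\mathcal F_t$ stays small, and so does the forward orbit of $v^s(z)$. These two points thus lie on the local unstable and local stable manifolds of $v(z)$ in the fibre. By transversality, $|v^u(z)-v(z)|$ satisfies the same bound. Flowing backward contracts this distance, so $|b^{(j)}-b|$ satisfies it too. For $N_0$ large, \eqref{eq:sep} shows that the orbit is matched.
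\end{proof}

We can now differentiate the whole marking. In the next statement, integrals on $M'$ are taken in the time of $Y$, and integrals on $M$ in the time of $X_0$. As before, $\sigma$ is the period-preserving bijection.

\begin{prop}\label{prop:linear}
Let $f$ be a test function. For almost every positive $\rho$ and every model $Y$ for $\rho$, there are a H\"older function $\hat f$ on $M'$ and a constant $C$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\int_c\hat f=\ell_f(\sigma c)$ for every periodic orbit $c$ of $Y$;
\item $\big|\int_I\hat f-\int_{\Psi(I)}f\big|\le C$ for every homoclinic segment $I$ that begins in $W^u_0$ and ends in $W^s_0$.
\end{enumerate}
\end{prop}

\begin{proof}
There are countably many possible manifolds $M'$. The pairs made of a function $\rho$ and a model for it therefore form a Borel subset of a Polish space. For each set $\mathcal U$ in a countable basis of its topology, the set $R_{\mathcal U}$ of functions $\rho$ that occur in a pair of $\mathcal U$ is a Suslin set.

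Consider the set of $\rho\in R_{\mathcal U}$ such that $\rho+tf\notin R_{\mathcal U}$ for all small $t\ne0$. It is a countable union of differences of Suslin sets, and it meets each line parallel to $f$ in a countable set. By (F) it is null. So for almost every $\rho$, each model for $\rho$ is a limit of models $Y_j$ for $\rho_j=\rho+t_jf$, with $0\ne t_j\to0$.

Let $u_j$ be the H\"older function such that $h_j$ maps a segment $I$ to a $Y_j$-segment of duration $\int_Iu_j$. Set $\hat f_j=(u_j-1)/t_j$, with $j$ large enough for Proposition \ref{prop:stable}. Let $I$ be as in (ii). Up to bounded end corrections, $h_j(I)$ is the homoclinic segment of $Y_j$ with the same $(b,a)$ as $I$. Since $\Hh(Y_j)\subset\Hh(X_0/\rho_j)$, its duration is $\int_{\Psi(I)}\rho_j+\O(1)$. The duration of $I$ is $\int_{\Psi(I)}\rho$. Subtracting, we get (ii) for $\hat f_j$.

Apply (ii) to homoclinic segments that shadow a periodic orbit $c$ for many turns. This shows that $\int_c\hat f_j$ does not depend on $j$. Now fix $c$ and let $j$ tend to infinity. The period of $h_j(c)$ is a period of $X_0/\rho_j$, and it tends to $\ell_\rho(\sigma c)$. As the periods of $X_0/\rho$ are simple and discrete, it equals $\ell_{\rho_j}(\sigma c)$ for $j$ large. Hence $\int_c\hat f_j=\ell_f(\sigma c)$, which is (i).
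\end{proof}

\section{End of the proofs}

Fix a countable family of non-negative test functions containing bump functions for a countable basis of open sets. Include in it a function $f_0$ that vanishes near $\gamma$ and is positive outside a small isolating neighbourhood of $\gamma$. From now on, $\rho$ satisfies Proposition \ref{prop:linear} for this family, has the properties of Remark \ref{rem:probe}, and has independent primitive periods. We fix a model $Y$ for $\rho$.

We use the theorem of Lopes and Thieullen \cite{LT}: for a transitive Anosov flow, a H\"older function with non-negative integrals on all periodic orbits is the sum of a non-negative H\"older function and the derivative of a continuous function along the flow. It applies to each $\hat f$. In particular,
\begin{equation}\label{eq:pos}
\int_I\hat f\ge-C\qquad\text{for every orbit segment }I .
\end{equation}

\begin{lemma}\label{lem:onto}
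We have $\Hh(Y)=\Hh(X)$.
\end{lemma}

\begin{proof}
Let $\theta\ge0$ be a H\"older function cohomologous to $\hat f_0$. By Proposition \ref{prop:linear}(i), there is $\epsilon>0$ such that $\int_c\theta\ge\epsilon$ for every periodic orbit $c$ that is not an iterate of $\gamma'$.

We claim that $\gamma'$ is the only complete orbit on which $\theta$ vanishes. Consider such an orbit. Closing up returns in its forward or backward limit set gives periodic orbits on which $\theta$ has small integral. These are iterates of $\gamma'$, so both limit sets meet $\gamma'$. We can then close up a long segment of the orbit itself, with both ends near $\gamma'$. The result must again be an iterate of $\gamma'$, which proves the claim.

By compactness, for each neighbourhood of $\gamma'$, the integral of $\theta$ is bounded below by a positive constant on all segments of some fixed length whose midpoint lies outside that neighbourhood.

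Now let $v\in\Hh(X)$ and $c_k=\sigma^{-1}(v\gamma^k)$. The integrals $\int_{c_k}\theta=\ell_{f_0}(v\gamma^k)$ are bounded. So Remark \ref{rem:pattern} applies to $(c_k)$, and gives $w_1,\dots,w_m\in\Hh(Y)\subset\Hh(X)$ with $\sum\tau(w_i)\equiv\tau(v)$ modulo $T$. By independence, $m=1$ and $v$ is a marking of the orbit $w_1$.
\end{proof}

\begin{lemma}\label{lem:bounded}
The images under $\Psi^u$ of unit strong unstable discs have bounded diameter in their leaves. The same holds for $\Psi^s$ and strong stable discs.
\end{lemma}

\begin{proof}
Let $D$ be an open unit strong unstable disc in the weak unstable manifold of $\gamma'$. Fix $\epsilon_1$ and $\delta$ as in Lemma \ref{lem:avoid}. We may assume that $\Psi^u(D)$ has diameter larger than $2\epsilon_1$. Choose $L>0$ such that $\Omega=\varphi_{-L}\Psi^u(D)$ has diameter $2\epsilon_1$. We must bound $L$ independently of $D$.

By (D), there is $z_0\in D$ with $m^+(z_0)\le C$. Set $y_0=\varphi_{-L}\Psi(z_0)$. Let $f$ be one of our bump functions, supported in a ball of radius $\delta/2$. The set $\Omega$ is path connected, so by Lemma \ref{lem:avoid} it contains a point $y$ whose forward orbit stays at distance at least $\delta/2$ from the support of $f$.

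The set $\Omega$ is also open in its leaf. Apply (D) for $X$ near $\varphi_Ry$, with $R\geq L$ very large. We get a homoclinic point $y_1\in\Omega$ whose orbit avoids the support of $f$ for times in $[0,R]$, and such that $m^+(\varphi_Ry_1)\le C$. By Lemma \ref{lem:onto}, we have $y_1=\varphi_{-L}\Psi(z_1)$ for a homoclinic point $z_1\in D$.

Choose $R'\ge L$ with $\varphi'_{-R'}D\subset W_0^u$. For $i=0,1$, let $I_i$ be the segment that starts at $\varphi'_{-R'}z_i$, passes through $z_i$, and ends in $W_0^s$. We stop $I_0$ at time $C$ after $z_0$, and $I_1$ at time $R-L+C$ after $z_1$.

The pasts of $z_0$ and $z_1$ are exponentially close, and the part of $I_0$ after $z_0$ is short. Together with \eqref{eq:pos}, this gives
\[
\int_{I_1}\hat f\ge\int_{I_0}\hat f-C .
\]
On $M$, the pasts of $y_0$ and $y_1$ are exponentially close as well. The part of $\Psi(I_1)$ after $y_1$ contributes $\O(1)$ to the integral of $f$. If $J$ denotes the segment from $y_0$ to $\Psi(z_0)$, we get
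\[
\int_{\Psi(I_1)}f\le\int_{\Psi(I_0)}f-\int_Jf+C .
\]
By Proposition \ref{prop:linear}(ii), these two inequalities imply $\int_Jf\le C$. Summing over finitely many bump functions whose sum is positive on $M$, we bound the length $L$ of $J$. The statement for $\Psi^s$ follows by reversing time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:global} and Theorem \ref{thm:periods}]
Two very close points of a strong unstable leaf stay at distance less than $1$ for a long time. By Lemma \ref{lem:bounded}, their images under $\Psi^u$ stay at bounded distance for that time, so they are very close too. Thus $\Psi^u$ is uniformly continuous along strong unstable leaves. Likewise $\Psi^s$ is uniformly continuous along weak stable leaves.

Given two nearby homoclinic points, the local strong unstable leaf of the first meets the local weak stable leaf of the second at a third homoclinic point. It follows that $\Psi$ is uniformly continuous on the dense set of homoclinic points. It extends to a continuous map $\Psi:M'\to M$ with $\Psi\circ\varphi'_t=\varphi_t\circ\Psi$, and this map extends $\Psi^u$ and $\Psi^s$.

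Apply Lemma \ref{lem:smooth} to the invariant section $z\mapsto(z,\Psi(z))$ of $M'\times M$, by induction on $m^-$. Uniform continuity provides the assumption on diameters. We obtain uniform bounds on all derivatives of $\Psi$ along the strong unstable leaves contained in the weak unstable manifold of $\gamma'$. By density, the bounds hold on all strong unstable leaves. The same argument applies to weak stable leaves. Journ\'e's theorem \cite{Jo} states that a function that is uniformly smooth along two such transverse foliations is smooth. So $\Psi$ is $\mathcal C^\infty$.

Let $\mathcal J=|\det\mathrm d\Psi|$. It is positive near $\gamma'$, where $\Psi$ extends the diffeomorphisms $\Psi^u$ and $\Psi^s$. It satisfies
\[
\mathcal J(\varphi'_tz)=\mathcal J(z)\exp\int_0^tg(\varphi'_\tau z)\,\mathrm d\tau,\qquad g=(\operatorname{div}X)\circ\Psi-\operatorname{div}Y .
\]
Consider segments that begin and end near $\gamma'$ and shadow a given periodic orbit for many turns. The integral of $g$ on them is bounded, so $g$ has zero integral on every periodic orbit. By Liv\v sic's theorem, $g=Yu$ with $u$ continuous. Then $\mathcal Je^{-u}$ is continuous and invariant, hence a positive constant.

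So $\Psi$ is a local diffeomorphism, and therefore a finite covering. The set $\Psi^{-1}(\gamma)$ consists of periodic orbits whose periods are multiples of $T$. By independence of the primitive periods, it is the single orbit $\gamma'$, which covers $\gamma$ once. Thus $\Psi$ is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\rho$ be $\G^s$ and satisfy the conclusion of Theorem \ref{thm:periods}. The functions $\zeta_X,\zeta_Y,Z_X,Z_Y$ have finite order, by \cite[Theorem 1 and the introduction of Chapter 3]{BJ}. By Hadamard's theorem, $\zeta_Y/\zeta_X$ and $Z_Y/Z_X$ are exponentials of polynomials. They tend to $1$ as $\operatorname{Re}z\to+\infty$, so they are equal to $1$.

By uniqueness of Dirichlet series and induction on the period, $Z_Y=Z_X$ implies that the primitive periods agree, with multiplicities. As they are independent over $\Q$, the only orbit of $Y$ with period $mT$ is the $m$-th iterate of $\gamma'$. So $\zeta_Y=\zeta_X$ gives
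\[
|\det(I-\mathcal P_{\gamma'}^m)|=|\det(I-\mathcal P_\gamma^m)|\qquad\text{for all }m\ge1 .
\]
With $p_m=\sum_j\nu_j^m$, we have
\[
\log|\det(I-\mathcal P_\gamma^m)|=m\log|\det P_u|-\sum_{l\ge1}\frac{p_{lm}}l ,
\]
and there is a similar formula for $\gamma'$. Letting $m\to\infty$ shows that $|\det P_u|$ is the same for both orbits. M\"obius inversion then shows that the $p_m$ are the same, so the two orbits have the same numbers $\nu_j$.

The set of unstable indices is stable under complex conjugation, and the product of the $\nu_j^2$ over this set is $|\det P_u|^{-2}$. By \eqref{eq:indep}, this determines the set. Hence $\gamma'$ and $\gamma$ have the same multipliers, and Theorem \ref{thm:periods} applies.
\end{proof}

\begin{thebibliography}{DDMO}

\bibitem[BDKL]{BDKL} P. B\'alint, J. De Simoi, V. Kaloshin and M. Leguil, \emph{Marked length spectrum, homoclinic orbits and the geometry of open dispersing billiards}, Comm. Math. Phys. 374 (2020).

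\bibitem[BJ]{BJ} Y. Guedes Bonthonneau and M. J\'ez\'equel, \emph{FBI transform in Gevrey classes and Anosov flows}, arXiv:2001.03610.

\bibitem[DDMO]{DDMO} J. DeWitt, S. Durham, J. Marshall Reber and T. A. O'Hare, \emph{A finite Livshits theorem and local length spectrum rigidity}, arXiv:2609.23762.

\bibitem[DK1]{DK1} K. Drach and V. Kaloshin, \emph{Unmarked spectral rigidity of expanding circle maps}, arXiv:2511.17452.

\bibitem[DK2]{DK2} K. Drach and V. Kaloshin, \emph{Prevalence of sparsity for negatively curved metrics}, arXiv:2610.12351.

\bibitem[DZ]{DZ} S. Dyatlov and M. Zworski, \emph{Dynamical zeta functions for Anosov flows via microlocal analysis}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[FH]{FH} T. Fisher and B. Hasselblatt, \emph{Hyperbolic flows}, European Mathematical Society, 2019.

\bibitem[Fr]{Fr} D. Fried, \emph{Meromorphic zeta functions for analytic flows}, Comm. Math. Phys. 174 (1995).

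\bibitem[GLP]{GLP} P. Giulietti, C. Liverani and M. Pollicott, \emph{Anosov flows and dynamical zeta functions}, Ann. of Math. 178 (2013).

\bibitem[GR]{GR} A. Gogolev and F. Rodriguez Hertz, \emph{Smooth rigidity for higher dimensional contact Anosov flows}, Ukrainian Math. J. (2024).

\bibitem[Hu]{Hu} T. Humbert, \emph{Local unmarked length spectrum rigidity for hyperbolic surfaces}, arXiv:2609.29188.

\bibitem[Je]{Je} M. J\'ez\'equel, \emph{Bound on the number of Ruelle resonances for Gevrey hyperbolic flows}, arXiv:2604.13702.

\bibitem[Jo]{Jo} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[Ll]{Ll} R. de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992).

\bibitem[LM]{LM} R. de la Llave and R. Moriy\'on, \emph{Invariants for smooth conjugacy of hyperbolic dynamical systems IV}, Comm. Math. Phys. 116 (1988).

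\bibitem[LT]{LT} A. O. Lopes and P. Thieullen, \emph{Sub-actions for Anosov flows}, Ergodic Theory Dynam. Systems 25 (2005).

\bibitem[Ma]{Ma} R. Ma\~n\'e, \emph{Expansive homeomorphisms and topological dimension}, Trans. Amer. Math. Soc. 252 (1979).

\bibitem[Po]{Po} M. Pollicott, \emph{On the rate of mixing of Axiom A flows}, Invent. Math. 81 (1985).

\bibitem[Ru]{Ru} D. Ruelle, \emph{Resonances of chaotic dynamical systems}, Phys. Rev. Lett. 56 (1986).

\bibitem[Rug]{Rug} H. H. Rugh, \emph{Generalized Fredholm determinants and Selberg zeta functions for Axiom A dynamical systems}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem[Sc]{Sc} E. Schenck, \emph{Exponential gaps in the length spectrum}, arXiv:1806.06764.

\bibitem[St]{St} S. Sternberg, \emph{On the structure of local homeomorphisms of Euclidean $n$-space, II}, Amer. J. Math. 80 (1958).

\bibitem[Su]{Su} T. Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. 121 (1985).

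\bibitem[Wo]{Wo} S. Wolpert, \emph{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. 109 (1979).

\bibitem[Yo]{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
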